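\documentclass[reqno,12pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\FF{\mathbb{F}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Aff{\mathbb{A}}
\newcommand\Oo{\mathcal{O}}
\newcommand\Uu{\mathcal{U}}
\newcommand\Ff{\mathcal{F}}
\newcommand\Gg{\mathcal{G}}
\newcommand\Nn{\mathcal{N}}
\newcommand\rank{\operatorname{rank}}
\newcommand\Swan{\operatorname{Swan}}

\begin{document}

\title[Tail bounds for ranks]{Tail bounds for Mordell--Weil ranks in families, and moments of the number of rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

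\begin{abstract}
Take a family of abelian varieties over a global function field, parametrized by an open subset of affine space, and choose the parameter at random from a box of size $X$. We show that the Mordell--Weil rank exceeds $x$ with probability $O(e^{-cx\log x})$, uniformly in $X$. There is no hypothesis on the monodromy, the reduction, the characteristic or the size of the constant field. In this generality the rate is best possible up to the value of $c$.

We deduce that in every such family of curves of genus at least two, all moments of the number of rational points on the non-isotrivial members are bounded. So the uniformity conjecture of Caporaso, Harris and Mazur, whose analogue fails in positive characteristic, holds in these families in $L^s$ for every finite $s$. Over number fields we obtain the same conclusions from the generalized Riemann hypothesis and one inequality of the Birch and Swinnerton-Dyer conjecture.
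\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
We work in two settings, function fields and number fields. In the first we show unconditionally that Mordell--Weil ranks in a family have tails thinner than any exponential.

Let $R$ be $\FF_q[t]$, with $|f|=q^{\deg f}$, or $\ZZ$, and let $k$ be its field of fractions. Every global field $K$ is a finite separable extension of such a $k$. Fix a basis $\theta_1=1,\theta_2,\dots$ of $K/k$ and put
$$
\Oo(X):=\Big\{\sum_j x_j\theta_j:\ x_j\in R,\ |x_j|\le X\Big\}.
$$
Fix also a non-empty open set $U\subseteq \Aff^n_K$ and real numbers $\omega_1,\dots,\omega_n\ge1$. Throughout the paper, $a$ is uniformly distributed in
$$
\Oo(X^{\omega_1})\times\cdots\times\Oo(X^{\omega_n}).
$$
An event that refers to the fibre over $a$ is understood to include the condition $a\in U(K)$.

\begin{theorem}[Tail bound for ranks]
\label{rank_bound}
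Let $K$ be a global function field and $A\to U$ an abelian scheme. For all $x\ge2$ and $X\ge2$,
$$
\PP\big(\rank A_a(K)\ge x\big)\ll e^{-cx\log x},
$$
where $c>0$ and the implied constant do not depend on $x$ or $X$.
\end{theorem}

In particular, for every $z>1$ the mean of $z^{\rank A_a(K)}$ stays bounded as $X$ grows. Curves of Ulmer show that $x\log x$ cannot be replaced by a function that grows faster; see Section \ref{ranks}.

\textbf{Remark:} The closest earlier result is due to Heath-Brown \cite[Theorem 2]{HB}. Assuming the generalized Riemann hypothesis (GRH), he proved a bound of this shape for the analytic rank in the family of all elliptic curves over $\QQ$.

Our main application is to curves. Let $C\to U$ be a smooth proper family of geometrically connected curves of genus $g\ge2$. Put $\Nn(a):=\#C_a(K)$ if $a\in U(K)$ and $C_a$ is not isotrivial, and $\Nn(a):=0$ otherwise. Isotrivial curves are omitted because they can have infinitely many points.

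\begin{theorem}[Tail bound for rational points]
\label{point_bound}
Let $K$ be a global function field. For all $x\ge3$ and $X\ge2$,
$$
\PP\big(\Nn(a)\ge x\big)\ll x^{-c\log\log x},
$$
where $c>0$ and the implied constant do not depend on $x$ or $X$. Consequently, for every $s>0$,
$$
\sup_{X\ge2}\ \EE\,\Nn(a)^s<\infty.
$$
\end{theorem}

Here is one concrete case. To our knowledge it is new even for $s=1$.

\begin{cor}
Fix a prime power $q$, a degree $d\ge4$ and $s>0$. For all $H\ge1$,
$$
\sum_F \#\big\{P\in\mathbf{P}^2(\FF_q(t)):F(P)=0\big\}^s\ll_{q,d,s} q^{\binom{d+2}{2}H}.
$$
The sum is over the ternary forms $F$ of degree $d$ that have coefficients in $\FF_q[t]$ of degree at most $H$ and define a smooth non-isotrivial curve.
\end{cor}

\textbf{Remark:} By H\"older's inequality, an event of probability $\delta$ contributes $O_{s,\epsilon}(\delta^{1-\epsilon})$ to $\EE\,\Nn(a)^s$. Hence if $\Nn(a)$ converges in distribution, at whatever rate, then all of its moments converge too.

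\subsection{}
Over number fields the properties of $L$-functions that we need are not known, and we assume them.

\begin{conj}[GRH and the rank inequality]
\label{standard}
Let $A'$ be an abelian variety over $\QQ$ of dimension $g$ and conductor $\mathfrak f(A')$. Then
$$
\Lambda(s):=\mathfrak f(A')^{s/2}\big((2\pi)^{-s}\Gamma(s)\big)^gL(A',s)
$$
extends to an entire function of order one with $\Lambda(s)=\pm\Lambda(2-s)$. All of its zeros lie on the line $\Re s=1$, and $\rank A'(\QQ)\le \operatorname{ord}_{s=1}\Lambda(s)$.
\end{conj}

\begin{theorem}[Number fields]
\label{number_fields}
Assume Conjecture \ref{standard}. Then Theorems \ref{rank_bound} and \ref{point_bound} hold for every number field $K$, with $\Nn(a)=\#C_a(K)$ for all $a\in U(K)$.
\end{theorem}

\subsection{}
Caporaso, Harris and Mazur \cite{CaHaMa} showed that the Bombieri--Lang conjecture implies a bound for the number of points on a curve over a number field in terms of the genus and the field alone. Concei\c c\~ao, Ulmer and Voloch \cite{CoUlVo} showed that no such bound holds for smooth non-isotrivial curves over $\FF_p(t)$, $p>3$. Their examples lie in families of the kind considered here, so Theorem \ref{point_bound} does not extend to the supremum of $\Nn(a)$.

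The known uniform bounds are exponential in the rank of the Jacobian. They are due to Buium and Voloch \cite{BuVo} in characteristic $p$, and to Dimitrov, Gao and Habegger \cite{DiGaHa} over number fields. Park \cite{Pa} asks how far these bounds can be used to control the distribution of the number of points in a family.

Earlier answers have come from Selmer groups, in families with special structure. Alp\"oge \cite{Al}, building on Bhargava and Gross \cite{BhGr}, bounded the average number of points on genus two curves over $\QQ$ with a marked Weierstrass point. Alp\"oge and Ho \cite{AlHo} bounded the moments of order less than $\log_25$ for integral points on elliptic curves. Smith \cite{Sm} obtained unconditional exponential moments of ranks in twist families over number fields. Over $\FF_q(t)$, Park \cite{Pa} treated twists of certain curves $y^\ell=F(x)$ with $F$ cubic, and Ellenberg and Landesman \cite{ElLa} studied Selmer moments of quadratic twists when $q$ is large. Where these methods apply, they often give finer information than ours.

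The explicit formula has mostly been used to bound the average rank. See Brumer \cite{Br} and Bal\c c\i k \cite{Ba} for elliptic curves over function fields. Conditional results over number fields were obtained by Michel \cite{Mi} for abelian varieties and by Jeong and Park \cite{JePa} for hyperelliptic Jacobians. Higher moments of analytic ranks of elliptic curves are bounded under GRH in \cite{HB,MiWo,PhSh}. A bound for the average rank does not bound the average number of points. For that one needs exponential moments, and one needs them for Jacobians.

We do not treat bases that are not open subsets of affine space, except by pulling back along a parametrization. In particular we say nothing about the set of all curves of a given large genus.

\subsection{}
We describe the argument briefly. The explicit formula bounds the rank by $O(m)$ plus a sum over primes of norm at most $X^{1/2m}$. This sum is short enough that its $2m$-th moment is that of a sum of independent variables, and we take $m$ proportional to $x$. This balance between length and moment is the one used by Heath-Brown \cite{HB}. It is applied to the values and the zeros of the Riemann zeta function by Soundararajan \cite{So} and Rodgers \cite{Ro}.

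A general family presents three further difficulties. First, the Frobenius traces have no explicit description, and their mean need not be small. We split off the constant part of the family and apply Deligne's theorem once, on the total space. Second, the reduction at bad places may be wild and is not determined by the residue class of $a$. We discard these places. That introduces normalized Frobenius eigenvalues inside the unit circle, but our majorant is non-negative on the whole disc. Third, a particular fibre may have a larger constant part than the family. Its $L$-function then has extra poles, which destroy positivity, and we use a second moment estimate to show that such fibres are exponentially rare.

To pass to rational points we must also handle curves defined over $K^p$, which the theorem of Buium and Voloch excludes. We show that each step of Frobenius descent costs only an additive term, and that many steps are very unlikely.

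\textbf{Notation:} We write $f\ll g$ or $f=O(g)$ when $|f|$ is at most a constant times $g$. All constants may depend on $K$, its chosen basis, the $\omega_i$ and the family. The positive constant $c$ may change from line to line. For a scheme $V$ over $\FF_q$, we write $\overline V$ for its base change to $\overline{\FF}_q$. Frobenius always means geometric Frobenius.

\section{Bounding ranks: a proof of Theorem \ref{rank_bound}}
\label{ranks}

\subsection{}
We begin with two reductions that are valid for all global fields.

First, we may suppose that $K=k$. Indeed, $\operatorname{Res}_{K/k}U$ is a non-empty open subset of $\Aff_k^{n[K:k]}$, and $\operatorname{Res}_{K/k}A$ is an abelian scheme over it, because $K/k$ is separable. Its fibre over $a$ has $A_a(K)$ as its group of $k$-points. In the coordinates given by the $\theta_j$, our box is a box of the same kind over $k$.

Second, $A$ extends to an abelian scheme $\pi:\mathcal A\to\Uu$, where $\Uu\subseteq\Aff^n_R$ is open with generic fibre $U$. We write $g$ for its relative dimension and $r(a):=\rank A_a(k)$. The complement of $\Uu$ is the common zero set of finitely many polynomials $\Delta_i\in R[y_1,\dots,y_n]$. If $a\in U(k)$, then for some $i$,
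\begin{equation}
\label{bad_places}
0<|\Delta_i(a)|\le X^{O(1)},
\end{equation}
and $a$ reduces into $\Uu$ at every prime that does not divide $\Delta_i(a)$.

For the rest of this section $k=\FF_q(t)$, so that $\Uu$ is an open subset of $\Aff^{n+1}_{\FF_q}$. Put $H:=\lfloor\log_qX\rfloor$. The coordinates of $a$ are polynomials of degree $O(H+1)$, and $a$ is uniformly distributed modulo any polynomial of degree at most $H$. We may assume that $H$ is large, since a bounded range of $H$ involves only finitely many fibres.

Fix a prime $\ell\nmid q$ and an embedding $\overline{\QQ}_\ell\to\mathbb C$. The sheaf $\Ff:=R^1\pi_*\QQ_\ell$ is lisse of rank $2g$ and pure of weight $1$. We use two theorems of Deligne \cite[3.3.1 and 3.4.1]{De} on a lisse sheaf that is pure of weight $1$ on a smooth variety over $\FF_q$. The eigenvalues of Frobenius on its cohomology $H^i_c$ have modulus at most $q^{(i+1)/2}$, and the sheaf is geometrically semisimple. The second statement gives a canonical decomposition over $\FF_q$,
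$$
\Ff=\Ff_0\oplus\Gg,
$$
in which $\Ff_0$ is geometrically constant and $\Gg$ has no geometric coinvariants.

For $u\in\Uu(\FF_{q^d})$, let $T_d(u)$ be the real part of the trace of the Frobenius of $\FF_{q^d}$ on $\Gg_u$. Put $T_d(u):=0$ at all other points of $\FF_{q^d}^{\,n+1}$. Thus $|T_d|\le2gq^{d/2}$. Define
$$
S_d(a):=q^{-d}\sum_{\tau\in\FF_{q^d}}T_d\big(\tau,a(\tau)\big).
$$

For $a\in U(k)$, let $V_a\subseteq\Aff^1$ be the non-empty open set of $\tau$ with $(\tau,a(\tau))\in\Uu$. We use the same letters for the pullbacks of our sheaves to $V_a$. Write the eigenvalues of Frobenius, with multiplicity, as
$$
qz_1,\dots,qz_{h(a)}\ \text{ on } H^1_c(\overline V_a,\Gg),\qquad
q\beta_1,\dots,q\beta_{b(a)}\ \text{ on } H^2_c(\overline V_a,\Gg).
$$

\begin{prop}[The explicit formula]
\label{explicit}
We have $|z_j|\le1$, $|\beta_i|=q^{1/2}$ and $b(a)\le2g$. For all $d\ge1$,
\begin{equation}
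\label{trace}
S_d(a)=\Re\sum_i\beta_i^d-\Re\sum_jz_j^d.
\end{equation}
At least $r(a)$ of the numbers $z_j$ are equal to $1$.
\end{prop}

\begin{proof}
The bound for $z_j$ is Deligne's. The group $H^2_c$ is the Tate twist by $-1$ of the geometric coinvariants, which gives the claims about the $\beta_i$. Since $H^0_c=0$, equation \eqref{trace} is the Grothendieck trace formula.

The last claim is Tate's inequality \cite{Ta}, whose proof we recall. Kummer theory embeds $A_a(k)\otimes\QQ_\ell$ in $H^1(V_a,\Ff^\vee)$. Since $H^0(\overline V_a,\Ff^\vee)$ has weight $-1$, the Hochschild--Serre sequence identifies $H^1(V_a,\Ff^\vee)$ with the Frobenius invariants of $H^1(\overline V_a,\Ff^\vee)$. By Poincar\'e duality, the eigenvalue $q$ therefore occurs at least $r(a)$ times on $H^1_c(\overline V_a,\Ff)$. As $V_a$ is open in $\Aff^1$, the eigenvalues on $H^1_c(\overline V_a,\QQ_\ell)$ are roots of unity. So those on $H^1_c(\overline V_a,\Ff_0)$ have modulus $q^{1/2}$, and every eigenvalue equal to $q$ comes from $\Gg$.
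\end{proof}

\subsection{}
For an integer $N\ge1$, define
$$
\Phi_N(z):=\frac1N+\frac2N\sum_{d=1}^{N}\Big(1-\frac dN\Big)\Re\,z^d.
$$
On the unit circle this equals $N^{-2}|1+z+\dots+z^{N-1}|^2$. It is harmonic, so it is non-negative on the closed unit disc, and $\Phi_N(1)=1$. Proposition \ref{explicit} thus gives
\begin{equation}
\label{majorant}
r(a)\le\sum_j\Phi_N(z_j)=\frac{h(a)}N+\frac2N\sum_{d=1}^{N}\Big(1-\frac dN\Big)\Big(\Re\sum_i\beta_i^d-S_d(a)\Big).
\end{equation}
The next three lemmas control the three quantities on the right.

\begin{lem}
\label{degree}
There is a constant $B_1\ge1$ such that $h(a)\le B_1H$ for all $a\in U(k)$ in our box.
\end{lem}

\begin{lem}
\label{moments}
There is a constant $B_2$ with the following property. If $m,N\ge1$ are integers with $2mN\le H$, and $w_1,\dots,w_N\in[-1,1]$, then
$$
\EE\,\Big|\frac1N\sum_{d=1}^Nw_dS_d(a)\Big|^{2m}\le(B_2m)^m.
$$
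\end{lem}

\begin{lem}
\label{poles}
We have $\PP\big(b(a)\ne0\big)\ll e^{-cH}$.
\end{lem}

We deduce the theorem first and prove the lemmas afterwards.

\begin{proof}[Proof of Theorem \ref{rank_bound}]
Take $N=\lceil\log_qH\rceil$ in \eqref{majorant} and use $|S_d(a)|\le2gq^{d/2}$. With Lemma \ref{degree} this gives the bound, familiar from \cite{Br,Me},
$$
r(a)\ll \frac HN+q^{N/2}\ll\frac H{\log H}.
$$
Also $r(a)\le h(a)\le B_1H$. So the probability in question is zero unless $x\le B_1H$ and $x\log x\ll H$, and we assume both. Lemma \ref{poles} then gives
$$
\PP\big(b(a)\neq0\big)\ll e^{-cx\log x}.
$$

We may also assume that $x\ge8B_1$. Now choose
$$
m:=\Big\lfloor\frac x{8B_1}\Big\rfloor,\qquad N:=\Big\lfloor\frac H{2m}\Big\rfloor.
$$
Then $1\le m\le H/8$, so $N\ge H/4m$ and $h(a)/N\le4B_1m\le x/2$. If $b(a)=0$ and $r(a)\ge x$, then \eqref{majorant} forces
$$
\Big|\frac1N\sum_{d=1}^N\Big(1-\frac dN\Big)S_d(a)\Big|\ge\frac x4.
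$$
By Lemma \ref{moments} and Markov's inequality, this has probability at most
$$
\Big(\frac{16B_2m}{x^2}\Big)^m\le\Big(\frac{2B_2}{B_1x}\Big)^m\ll e^{-cx\log x}.
$$
Adding the two probabilities proves the theorem.
\end{proof}

\textbf{Remark:} The rate of decay is optimal for every $q$. Consider the family $\eta^2+\xi\eta=\xi^3-a$ over $\FF_q(t)$, with $\omega_1=1$, and let $p$ be the characteristic. Ulmer \cite[Theorem 1.5]{Ul} proved that for $H=p^\nu+1$ the fibre over $a=t^H$ has rank at least $x:=(p^\nu-1)/2\nu$. For large $\nu$ we have $H\ll x\log x$. So for $X=q^H$ and some constant $c'$,
$$
\PP\big(r(a)\ge x\big)\ge q^{-H-1}\ge e^{-c'x\log x}.
$$
This concerns bounds that are uniform in $X$. If one lets $X\to\infty$ first, much faster decay is to be expected.

\subsection{}
It remains to prove the lemmas.

\begin{proof}[Proof of Lemma \ref{degree}]
Let $\Sigma$ be the set of geometric points of $\mathbf P^1\setminus V_a$. By \eqref{bad_places}, $\#\Sigma\ll H$. Since $\Gg$ is a summand of $\Ff$ and $\dim H^2_c(\overline V_a,\Ff)\le2g$, the Grothendieck--Ogg--Shafarevich formula gives
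$$
h(a)\le\dim H^1_c(\overline V_a,\Ff)\le2g\,\#\Sigma+\sum_v\Swan_v(\Ff)\deg v,
$$
where $v$ runs over the places of $k$.

Swan conductors are non-negative and additive in exact sequences, and they are unchanged by duality and by reduction modulo $\ell$ \cite[Ch.~1]{Ka}. The Galois module $A_a[\ell]$ is a quotient of the permutation module over $\FF_\ell$ on its own elements. Let $\mathfrak d_a$ be the discriminant divisor of the finite \'etale $k$-scheme $A_a[\ell]$. By the conductor--discriminant formula, $\mathfrak d_a$ is the Artin conductor of the corresponding permutation representation. Therefore
$$
\Swan_v(\Ff)=\Swan_v(A_a[\ell])\le v(\mathfrak d_a),
$$
and it suffices to show that $\deg\mathfrak d_a\ll H$.

As $k$ is infinite, every finite \'etale $k$-algebra has a single generator. Lifting a generator, we see that each point of $U(k)$ has a principal open neighbourhood over which $A[\ell]$ is given by an equation $\Psi(y,z)=0$, monic in $z$ of degree $\ell^{2g}$. After rescaling $z$ we may suppose that $\Psi\in R[y][z]$. Finitely many such neighbourhoods cover $U(k)$, because $U$ is noetherian.

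So $A_a[\ell]$ is defined by a monic separable polynomial $\Psi(a,z)$ whose coefficients are polynomials in $t$ of degree $O(H)$. Its discriminant is a non-zero polynomial of degree $O(H)$, and is divisible by the finite part of $\mathfrak d_a$. At infinity, multiply the roots by $t^{-M}$, with $M\ll H$ large enough to make them integral there. The discriminant is then multiplied by $t^{-M\ell^{2g}(\ell^{2g}-1)}$, so $v_\infty(\mathfrak d_a)\le M\ell^{4g}\ll H$.
\end{proof}

For the next proof we recall a form of Khintchine's inequality. If $Y_j$ are finitely many independent real random variables with $|Y_j|\le\sigma_j$, then
\begin{equation}
\label{khintchine}
\Big(\EE\,\Big|\sum_jY_j\Big|^{2m}\Big)^{1/2m}\le\Big|\sum_j\EE\,Y_j\Big|+2\sqrt m\,\Big(\sum_j\sigma_j^2\Big)^{1/2}.
\end{equation}
To see this, take independent copies $Y_j'$ and independent random signs $\epsilon_j$. By Jensen's inequality and symmetry, the $2m$-th moment of $\sum(Y_j-\EE Y_j)$ is at most that of $\sum\epsilon_j(Y_j-Y_j')$. The latter is at most $(2m-1)!!\,(4\sum\sigma_j^2)^m$, and $(2m-1)!!\le m^m$. Expanding the power shows that \eqref{khintchine} still holds if the variables are only $2m$-wise independent.

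\begin{proof}[Proof of Lemma \ref{moments}]
For each monic irreducible $v\in R$ of degree $d\le N$, choose a root $\tau_v\in\FF_{q^d}$ and put
$$
Y_v:=\frac{w_d\,d}{Nq^d}\,T_d\big(\tau_v,a(\tau_v)\big).
$$
This does not depend on the choice of root. At most $2q^{d/2}$ elements of $\FF_{q^d}$ lie in a proper subfield containing $\FF_q$, and they contribute at most $4g$ to $|S_d(a)|$. Hence
\begin{equation}
\label{prime_sum}
\frac1N\sum_{d=1}^Nw_dS_d(a)=\sum_vY_v+O(1).
\end{equation}

The variable $Y_v$ depends only on $a$ modulo $v$. Since $2mN\le H$, these variables are $2m$-wise independent. We may take $\sigma_v=2gd/(Nq^{d/2})$, and there are at most $q^d/d$ primes of degree $d$, so
$$
\sum_v\sigma_v^2\le\frac{4g^2}{N^2}\sum_{d=1}^Nd\le4g^2.
$$

For the mean, note that $a(\tau_v)$ is uniformly distributed in $\FF_{q^d}^{\,n}$. Restoring the $\tau$ that lie in proper subfields, we find
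$$
\sum_{\deg v=d}\EE\,Y_v=\frac{w_d}N\Big(q^{-d(n+1)}\sum_{u\in\Uu(\FF_{q^d})}T_d(u)+O(1)\Big).
$$
The variety $\Uu$ is smooth and geometrically connected of dimension $n+1$, and $\Gg$ has no geometric coinvariants on it. So $H_c^{2n+2}(\overline\Uu,\Gg)=0$. The other groups $H^i_c(\overline\Uu,\Gg)$ do not depend on $d$ or $H$, and their eigenvalues have modulus at most $q^{n+1}$. By the trace formula, the sum over $u$ is $O(q^{d(n+1)})$. Thus $\sum_v\EE\,Y_v=O(1)$, and the lemma follows from \eqref{khintchine} and \eqref{prime_sum}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{poles}]
Put $D:=6^{2g}$ and $d_0:=\lfloor H/2D\rfloor$, and suppose that $b(a)\ne0$. By Dirichlet's theorem on simultaneous approximation, there is an integer $1\le j\le D$ such that every $\beta_i^{jd_0}$ has argument in $[-\pi/3,\pi/3]$. As $H$ is large, \eqref{trace} and Lemma \ref{degree} give
$$
S_{jd_0}(a)\ge\tfrac12q^{d_0/2}-B_1H\ge\tfrac14q^{d_0/2}.
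$$
On the other hand, apply Lemma \ref{moments} with $m=1$, $N=d$ and only $w_d$ non-zero. It shows that $\EE\,S_d(a)^2\le B_2d^2$ whenever $2d\le H$. Applying Markov's inequality for each of the $D$ values of $j$, we obtain
$$
\PP\big(b(a)\ne0\big)\le16DB_2H^2q^{-d_0}\ll e^{-cH},
$$
as required.
\end{proof}

\section{Counts of rational points: a proof of Theorem \ref{point_bound}}

\subsection{}
In this section $K$ is any global function field, $p$ is its characteristic, and again $H=\lfloor\log_qX\rfloor$ is large. We say that a curve over $K$ is \emph{defined over} a subfield if it is the base change of a curve over that subfield. All curves are smooth, projective and geometrically connected, of genus $g\ge2$. We use the following result of \cite{BuVo}, as stated in \cite[Th\'eor\`eme 2.1]{PaPa}.

\begin{theorem}[Buium--Voloch]
\label{BV}
Let $Z/K$ be a curve that is not defined over $K^p$, embedded in its Jacobian $J$. If $\Gamma$ is a subgroup of $J(K^{\mathrm{sep}})$ with $\Gamma/p\Gamma$ finite, then
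$$
\#(Z\cap\Gamma)\le\#(\Gamma/p\Gamma)\,(3p)^g(8g-2)\,g!.
$$
\end{theorem}

We need two lemmas to deal with the remaining curves.

\begin{lem}
\label{descent}
Let $Z/K$ be a curve defined over $K^{p^e}$ but not over $K^{p^{e+1}}$, and let $r$ be the rank of its Jacobian over $K$. Then
$$
\#Z(K)\le p^{r+g}\big((3p)^g(8g-2)\,g!+2e\big).
$$
\end{lem}

\begin{lem}
\label{inseparable}
If $C_a$ is not isotrivial, there is a largest integer $e(a)$ such that $C_a$ is defined over $K^{p^{e(a)}}$. Uniformly in $X$ and in integers $j\ge0$,
$$
\PP\big(C_a\text{ is not isotrivial and }e(a)\ge j\big)\ll\exp(-cp^j).
$$
\end{lem}

\textbf{Remark:} Pacheco and Pazuki \cite{PaPa} also remove the hypothesis of Theorem \ref{BV} by Frobenius descent. Their bound involves the conductor, which grows in our families. The logarithmic derivative that we use for Lemma \ref{descent} is a known tool for constant curves; compare \cite{BeVo}.

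\begin{proof}[Proof of Theorem \ref{point_bound}]
The Jacobians of the fibres form an abelian scheme over $U$; let $r(a)$ denote their ranks. By Lemma \ref{descent} there is a constant $B$ with
$$
\Nn(a)\le B\,(e(a)+1)\,p^{r(a)}
$$
for all non-isotrivial fibres. So $\Nn(a)\ge x$ implies that $p^{r(a)}\ge(x/B)^{1/2}$ or $e(a)+1\ge(x/B)^{1/2}$. For large $x$, the first event has probability $O(x^{-c\log\log x})$ by Theorem \ref{rank_bound}. The second obeys the same bound by Lemma \ref{inseparable}. This proves the tail bound. The moments are bounded because $\int_3^\infty x^{s-1-c\log\log x}\,dx$ converges for every $s$.
\end{proof}

\subsection{}
We now prove the two lemmas.

\begin{proof}[Proof of Lemma \ref{descent}]
Write $K_i:=K^{p^i}$. Let $Z_0$ be a model of $Z$ over $K_e$, with Jacobian $J$. Then
$$
Z_0(K_e)\subseteq Z_0(K_{e-1})\subseteq\dots\subseteq Z_0(K_0)=Z(K).
$$
Each group $J(K_i)$, for $0\le i\le e$, is finitely generated of rank at most $r$, and its $p$-torsion has order at most $p^g$. Hence
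\begin{equation}
\label{mod_p}
\#\big(J(K_i)/pJ(K_i)\big)\le p^{r+g}.
\end{equation}

The curve $Z_0$ is not defined over $K_e^p$. If it has a point over $K_e$, we use that point to embed it in $J$, and apply Theorem \ref{BV} over the field $K_e$ with $\Gamma=J(K_e)$. In either case
$$
\#Z_0(K_e)\le p^{r+g}(3p)^g(8g-2)\,g!.
$$
It remains to show that, for $F=K_i$ with $0\le i<e$, at most $2p^{r+g}$ points of $Z_0(F)$ lie outside $Z_0(F^p)$.

Since $K_e\subseteq F^p$, the space $\Omega:=\Omega_{F/K_e}$ has dimension one over $F$, and the kernel of $d:F\to\Omega$ is $F^p$. Let $W:=H^0(Z_0,\Omega^1_{Z_0/K_e})$, which we identify with the space of invariant differentials on $J$. Pulling back differentials along a point $P\in Z_0(F)$ or $Q\in J(F)$ gives $K_e$-linear maps
$$
\rho(P):W\to\Omega,\qquad\rho_J(Q):W\to\Omega.
$$
By invariance, $\rho_J$ is additive in $Q$, so it vanishes on $pJ(F)$. The difference map $Z_0\times Z_0\to J$ pulls $w\in W$ back to $\mathrm{pr}_1^*w-\mathrm{pr}_2^*w$. Therefore
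$$
\rho(P)-\rho(P')=\rho_J([P-P']).
$$
By \eqref{mod_p}, $\rho$ takes at most $p^{r+g}$ values on $Z_0(F)$.

Now $\rho(P)$ is the evaluation map $W\to P^*\Omega^1_{Z_0/K_e}$, followed by the natural map $P^*\Omega^1_{Z_0/K_e}\to\Omega$ between one-dimensional $F$-vector spaces. The second map vanishes exactly when the affine coordinates of $P$ have zero differential, that is, when $P\in Z_0(F^p)$. For every other $P$ it is an isomorphism, so $\rho(P)$ determines the image of $P$ under the canonical map. Each fibre of the canonical map has at most two points, which completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{inseparable}]
Embed the coarse moduli space of curves of genus $g$ in a projective space over $\FF_p$. The moduli map of our family then has the form $(f_0:f_1:\cdots)$, where the polynomials $f_i\in K[y_1,\dots,y_n]$ have no common zero on $U$.

If $C_a$ is defined over $K^{p^j}$, then every ratio $f_i(a)/f_{i'}(a)$ with non-zero denominator lies in $K^{p^j}$. If $C_a$ is not isotrivial, one of these ratios is a non-constant element of $K$, and its degree is $O(H)$. So $e(a)$ is finite, and
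\begin{equation}
\label{e_small}
p^{e(a)}\ll H.
\end{equation}

If all the ratios $f_i/f_{i'}\in K(y)$ are algebraic over $\FF_p$, then every fibre is isotrivial and there is nothing to prove. Otherwise we may write one of them as
$$
f_i/f_{i'}=(u/w)^{p^{e_0}},
$$
where $u,w\in K[y]$ and $u/w$ is not a $p$-th power in $K(y)$. Let $\partial$ be the extension of $d/dt$ to $K$, acting on polynomials through their coefficients. With new variables $y'_1,\dots,y'_n$, put
$$
\mathcal D:=\partial+\sum_{l=1}^ny'_l\frac{\partial}{\partial y_l},\qquad
G(y,y'):=f_{i'}\,w\,\big(w\,\mathcal Du-u\,\mathcal Dw\big).
$$
The differential of $u/w$ is not zero, and $dt,dy_1,\dots,dy_n$ is a basis of $\Omega_{K(y)/\FF_p}$. Hence $G$ is a non-zero polynomial. If $e(a)>e_0$, then either $f_{i'}(a)w(a)=0$ or $u(a)/w(a)\in K^p$. In both cases $G(a,\partial a)=0$.

We bound the probability of this equation by separating $a$ from its derivative, in the manner of Poonen \cite{Po}. Let $E$ be the set of elements of $\FF_q[t^p]$ of degree at most $H$, so that $\#E\ge q^{H/p}$. Our box is an additive group, and it contains $E^n$ because $\theta_1=1$. We may therefore realize $a$ as $a_0+a_1$, where $a_0$ is uniform in the box and $a_1$ is independent and uniform in $E^n$. Then $\partial a=\partial a_0$.

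The coordinates of $\partial a_0$ are independent, and each is uniform on a set of at least $q^{H/2}$ elements. By the Schwartz--Zippel lemma, $G(y,\partial a_0)$ is the zero polynomial in $y$ with probability $O(q^{-H/2})$. When it is not, the same lemma applied to $a_1$ shows that $G(a_0+a_1,\partial a_0)=0$ with conditional probability $O(q^{-H/p})$. Thus
$$
\PP\big(C_a\text{ is not isotrivial and }e(a)>e_0\big)\ll q^{-H/p}.
$$
By \eqref{e_small}, the event in the lemma is empty unless $H\gg p^j$. This proves the lemma for $j>e_0$, and it is trivial for $j\le e_0$.
\end{proof}

\section{Number fields: a proof of Theorem \ref{number_fields}}

\subsection{}
In this section we assume Conjecture \ref{standard}, and $p$ runs over the rational primes. For the bound on ranks we may take $K=\QQ$, by the reduction in Section \ref{ranks}. We keep the notation $\pi:\mathcal A\to\Uu\subseteq\Aff^n_\ZZ$ and $r(a)$ from there.

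Let $A'/\QQ$ be an abelian variety, and let $t_p(A')$ be the $p$-th Dirichlet coefficient of $L(A',s)$, so that $|t_p(A')|\le2\sqrt p\,\dim A'$. Write the zeros of $\Lambda$ as $1+i\gamma$. For $\lambda\ge1$, put
$$
\phi_\lambda(p):=\frac{2\log p}{\lambda p}\max\Big(1-\frac{\log p}\lambda,\,0\Big).
$$
Mestre's explicit formula \cite{Me}, with the test function $\max(1-|u|/\lambda,0)$, gives
\begin{equation}
\label{mestre}
\sum_\gamma\Big(\frac{\sin(\lambda\gamma/2)}{\lambda\gamma/2}\Big)^2=\frac{\log\mathfrak f(A')}\lambda-\sum_p\phi_\lambda(p)\,t_p(A')+O(\dim A').
\end{equation}
The error term contains the gamma factors and the higher prime powers, estimated trivially.

For $y\in\FF_p^n$, let $T_p(y)$ be the trace of Frobenius of the abelian variety $\mathcal A_y$ if $y\in\Uu(\FF_p)$. Otherwise put $T_p(y):=-2g\sqrt p$. Then $t_p(A_a)\ge T_p(a\bmod p)$ for every $p$ and every $a\in U(\QQ)$ in our box. Define
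$$
D_\lambda(a):=\sum_p\phi_\lambda(p)\,T_p(a\bmod p).
$$
The exponents in the conductor of an abelian variety over $\QQ$ are bounded in terms of its dimension \cite{BrKr}. So \eqref{bad_places} gives $\log\mathfrak f(A_a)\ll\log X$. Since the left side of \eqref{mestre} is at least the rank, there is a constant $B_3$ such that
\begin{equation}
\label{majorant_Q}
r(a)\le B_3\Big(\frac{\log X}\lambda+1\Big)-D_\lambda(a).
\end{equation}

\begin{lem}
\label{moments_Q}
There is a constant $B_4$ such that $\EE\,|D_\lambda(a)|^{2m}\le(B_4m)^m$ for all integers $m\ge1$ and all $\lambda\ge1$ with $3m\lambda\le\log X$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{number_fields}]
Taking $\lambda=1$ in \eqref{majorant_Q} shows that $r(a)\ll\log X$. So we may assume that $x\ll\log X$, and also that $x$ is large. For a small constant $\kappa>0$, put
$$
m:=\lfloor\kappa x\rfloor,\qquad\lambda:=\frac{\log X}{3m}.
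$$
If $\kappa$ is small enough, then $\lambda\ge1$ and $B_3(3m+1)\le x/2$. By \eqref{majorant_Q} and Lemma \ref{moments_Q},
$$
\PP\big(r(a)\ge x\big)\le\PP\big(|D_\lambda(a)|\ge x/2\big)\le\Big(\frac{4B_4m}{x^2}\Big)^m\ll e^{-cx\log x}.
$$
This proves the bound on ranks over every number field $K$.

Dimitrov, Gao and Habegger \cite[Theorem 1.1]{DiGaHa} proved that a curve of genus $g\ge2$ over $K$, whose Jacobian has rank $r$, has at most $B^{1+r}$ rational points. Here $B$ depends only on $g$ and $[K:\QQ]$. Applying the bound on ranks to the Jacobians of the $C_a$ gives the tail bound for $\Nn(a)$, and the moments follow as before.
\end{proof}

\subsection{}
We end with the proof of the moment estimate.

\begin{proof}[Proof of Lemma \ref{moments_Q}]
Let $A_0/\QQ$ be the $\QQ(U)/\QQ$-trace of the generic fibre of $A$; it may be zero. We first claim that
\begin{equation}
\label{mean_Q}
p^{-n}\sum_{y\in\FF_p^n}T_p(y)=t_p(A_0)+O(1).
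\end{equation}
Fix a prime $\ell$ and let $\Ff:=R^1\pi_*\QQ_\ell$ on $\Uu[1/\ell]$. By the Lang--N\'eron theorem, the geometric invariants of $\Ff^\vee$ on $U$ form the rational Tate module of $A_0$. Poincar\'e duality then gives an isomorphism of Galois modules
$$
H^{2n}_c(U_{\overline\QQ},\Ff)\cong H^1(A_{0,\overline\QQ},\QQ_\ell)(-n).
$$
The direct images of $\Ff$ with compact support are constructible sheaves on $\operatorname{Spec}\ZZ[1/\ell]$, so they are lisse away from finitely many primes. For all large $p$, the trace formula and Deligne's bound therefore give
$$
\sum_{y\in\Uu(\FF_p)}T_p(y)=p^nt_p(A_0)+O(p^n).
$$
The other $O(p^{n-1})$ points of $\FF_p^n$ contribute $O(p^{n-1/2})$. The finitely many remaining primes affect only the implied constant. This proves \eqref{mean_Q}.

Now let the points $y_p\in\FF_p^n$ be independent and uniformly distributed, and put $Y_p:=\phi_\lambda(p)T_p(y_p)$ and $\sigma_p:=2g\sqrt p\,\phi_\lambda(p)$. Chebyshev's estimates give
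$$
\sum_p\phi_\lambda(p)\ll1,\qquad\sum_p\sigma_p^2\ll1,\qquad\sum_p\sigma_p\ll e^{\lambda/2}.
$$
For the fixed variety $A_0$, the left side of \eqref{mestre} is at most $\sum_\gamma\min(1,4\gamma^{-2})$, which is finite. Hence $\sum_p\phi_\lambda(p)t_p(A_0)=O(1)$, uniformly in $\lambda$, and \eqref{mean_Q} gives $\sum_p\EE\,Y_p=O(1)$. By \eqref{khintchine}, the $2m$-th moment of $\sum_pY_p$ is at most $(Bm)^m$ for some constant $B$.

To compare this moment with that of $D_\lambda(a)$, expand both $2m$-th powers. The term indexed by $p_1,\dots,p_{2m}$ depends on $a$ only modulo an integer $M\le e^{2m\lambda}\le X$. Each residue class modulo $M$ has probability $M^{-n}(1+O(M/X))$. So the two moments differ by
$$
O\Big(\frac{e^{2m\lambda}}X\Big(\sum_p\sigma_p\Big)^{2m}\Big)=O\Big(B'^{\,2m}\,\frac{e^{3m\lambda}}X\Big)
$$
for some constant $B'$. Since $e^{3m\lambda}\le X$, the lemma follows.
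\end{proof}

\end{document}
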